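\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\La}{\Lambda}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\OT}{OT}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Annealed Sinkhorn--Newton: optimal transport in $\tO(\e^{-1/2})$ parallel depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sinkhorn's algorithm approximates optimal transport to additive accuracy $\e$ in $\tO(\e^{-2})$ iterations, each of which takes near-linear work and is highly parallel. The best known dimension-free bound for any method with such iterations is $\tO(\e^{-1})$. We give an annealing method that needs $\tO(\e^{-1/2})$ iterations, each consisting of polylogarithmically many Laplacian solves and sparse matrix--vector products. It solves every $m\times n$ problem with costs in $[0,1]$ in depth $\tO(\e^{-1/2})$ and work $\tO(mn\,\e^{-1/2})$. It also finds a $(1-\e)$-approximate maximum matching in a bipartite graph with $S$ edges in the same depth and work $\tO(S\e^{-1/2})$. The method runs Gibbs kernels at logarithmically many temperatures, couples them by a spectral barrier, and limits the speed of the dual potentials. The polylogarithmic factors are large, and we make no claim about practical performance.
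\end{abstract}

\section{Introduction}

Entropic methods dominate computational optimal transport (OT) because their iterations are cheap and parallel \cite{Cut,AWR}. Their weakness is the number of iterations needed at low temperature, which annealing is meant to reduce \cite{Sch,Chi}. Lipinski and Buze \cite{LB} recently proved that annealed Sinkhorn converges when the dual potentials are preserved across temperature changes. Their bound on the cost gap after $t$ iterations is $O(t^{-1/2})$, with an instance-dependent constant.

The question behind this line of work is how fast the gap can be made to decay, uniformly over instances, using iterations of near-linear work and polylogarithmic depth. Since \cite{JST}, the best answer has been $\tO(t^{-1})$. We obtain $\tO(t^{-2})$ for a prescribed horizon $t$.

\subsection{Related work}

\paragraph{Parallel complexity of OT.}
Sinkhorn's algorithm needs $\tO(\e^{-2})$ iterations \cite{DGK}. Work $\tO(mn/\e)$ was obtained in \cite{BJKS,Qua}. Jambulapati, Sidford and Tian \cite{JST} combined this work bound with depth $\tO(1/\e)$, and their approach extends to bipartite matching \cite{AJJST}. Interior point methods have depth $\tO(\sqrt{m+n})$ \cite{LS}, with near-linear work on dense instances \cite{BGJV}. Algebraic matching algorithms have polylogarithmic depth but rely on dense matrix inversion \cite{MVV}. The almost-linear time algorithm of \cite{CKL} is sequential. To our knowledge, no depth bound polynomially below $\min\{1/\e,\sqrt{m+n}\}$ was known with work $\tO(mn/\e)$.

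\paragraph{Annealing with momentum.}
The proximal method IPOT \cite{Xie} is annealed Sinkhorn with an inertial correction \cite{CS,LB}. Our update is a linearised proximal step of a similar kind. We replace the marginal projections by box-constrained Newton steps, which were introduced for matrix scaling in \cite{CMTV,ALOW}.

\paragraph{Other ideas used here.}
Kathuria, Liu and Sidford \cite{KLS} lengthened interior point steps for unit-capacity flows by controlling them in $\ell^\infty$, using $\ell^p$-flow solvers. Their analysis suggested the exponent $1/2$. Tracking noisy weights with an exponential potential comes from \cite{LS}. Our barrier is inspired by the use of reweighted eigenvalues for vertex expansion \cite{KLT}.

\subsection{Our contributions}
\begin{enumerate}
\item We introduce an annealed Sinkhorn--Newton method and prove that it reaches accuracy $\e$ in $\tO(\e^{-1/2})$ iterations, for arbitrary marginals and bounded costs (Theorem~\ref{thm:conv}).
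\item We implement each iteration in near-linear work and polylogarithmic depth (Theorem~\ref{thm:par}). This improves both bounds of \cite{JST} by a factor $\e^{-1/2}$, up to logarithms.
\item We deduce the same bounds for approximate bipartite matching (Corollary~\ref{cor:match}).
\end{enumerate}

\subsection{Organisation of the paper}
Section~\ref{sec:back} fixes the setting. Section~\ref{sec:alg} presents the method and its convergence, and Section~\ref{sec:par} its parallel complexity. Section~\ref{sec:conc} concludes, and Section~\ref{sec:proofs} gives the proofs.

\section{Background}\label{sec:back}

\paragraph{Optimal transport.}
For probability vectors $p\in\R^m$, $q\in\R^n$ and $C\in[0,1]^{m\times n}$, let $\Gamma(p,q)$ be the set of couplings and put $\OT(p,q)=\min_{\pi\in\Gamma(p,q)}\langle C,\pi\rangle$. The input lists $S$ entries of $C$, and all unlisted entries equal $1$. A dense input has $S=mn$.

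We use the rounding map $R$ of \cite{AWR}. Given $\pi\ge0$, it scales down the rows whose sums exceed $p$, and then the columns whose sums exceed $q$. It then adds a nonnegative rank-one matrix so that $R(\pi)\in\Gamma(p,q)$.

\paragraph{Network form.}
Take a vertex for each row and each column, and a ground vertex $0$, so that there are $N=m+n+1$ vertices. Each listed entry gives an arc $e=(i,j)$ of cost $\bar C_e=1+C_{ij}$. Each $v\ne0$ gives arcs $(v,0)$ and $(0,v)$ of cost $1$. Put $b=(p,-q,0)$. For potentials $y\in\R^N$ and $e=(u,v)$, write $(By)_e=y_u-y_v$, and call $s_e=\bar C_e-(By)_e$ the \emph{slack} of $e$. Finally, let $\nu_0=2$ and $\nu_v=|b_v|+1/N$ for $v\neq0$, so that $\sum_v\nu_v\le5$.

\paragraph{Notation and model.}
Let $P=N/\e$ and $\La=\lceil C_0\log P\rceil$, where $C_0$ is a large absolute constant. After decreasing $\e$ by a constant factor, we may assume $\La^{1000}\le P$. The symbol $\tO$ hides powers of $\La$, and \emph{with high probability} means with probability at least $1-1/P$. Work and depth count real arithmetic operations, including $\exp$ and $\log$.

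We use two published tools.
\begin{itemize}
\item A symmetric diagonally dominant (SDD) system with condition number $P^{O(1)}$ can be solved to relative error $P^{-O(1)}$ in $\tO(1)$ depth and $\tO(1)$ work per nonzero entry \cite{PS}.
\item Given $P^{O(1)}$ vectors of bounded norm, a normalised random sign matrix with $O(\eta^{-2}\log P)$ rows preserves their inner products to within $\eta$ \cite{Ach}.
\end{itemize}
In both cases the failure probability can be taken to be $P^{-10}$.

\section{Annealed Sinkhorn--Newton and its convergence}\label{sec:alg}

\subsection{The annealing scheme}

The parameters are
\begin{gather*}
K=\lceil\tfrac12\log_2(1/\e)\rceil+9,\qquad h=\La^{-170}2^{-K},\qquad r=\La^{10}h,\qquad \sigma_k=2^{-k}\La^{51}h,\\
U=\La^{-27},\qquad \tau=P^{-30},\qquad d=\La^2,\qquad \kappa=2d+1 .
\end{gather*}
Here $h$ is the annealing rate, $r$ controls the speed of the potentials, and $\sigma_0>\dots>\sigma_K$ are temperature scales. Note that $\sigma_K=\La^{221}h^2\le\La^{-119}\e$.

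\paragraph{Variables.}
There is an \emph{arc variable} $c=(e,k)$ for each arc $e$ and $0\le k\le K$. There is a \emph{vertex variable} $c=(v,k)$ for each vertex $v$ and $1\le k\le K$. Each variable has a weight $\theta_c>0$ and a fixed \emph{mobility},
\[
\mu_{(e,k)}=\mu_k:=2^{-k}\La^{-28},\qquad \mu_{(v,k)}=\La^{-22}.
\]
The weights define a flow $x$ and, for the current inverse temperature $\beta$, an imbalance $\ell$:
\[
x_e=\sum_k\theta_{(e,k)}/\sigma_k,\qquad \ell=\beta b-B^\top x .
\]
The current plan $\pi$ is the restriction of $x/\beta$ to the listed entries.

\paragraph{The barrier.}
Fix $k\ge1$ and drop it from the notation. With $\chi_e=(\one_u+\one_v)/2$ for $e=(u,v)$, set
\[
A=\diag(\nu)+\sum_e\theta_e\chi_e\chi_e^\top,\qquad
\Omega=\diag(\theta_v),\qquad
M=\Omega^{-1/2}A\Omega^{-1/2},\qquad
F_k=\frac{\tr M^\kappa}{\kappa}.
\]
The matrix $M$ is positive definite and entrywise nonnegative. Let $F_0=\sum_e\theta_{(e,0)}$, $F=\sum_kF_k$ and $g=\nabla F(\theta)$. In terms of the vectors $\zeta_v=\theta_v^{-1/2}M^d\one_v$, for $k\geq1$ we have
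\begin{equation}\label{eq:g}
g_e=\tfrac14\|\zeta_u+\zeta_v\|_2^2,\qquad
-g_v=Y_v:=(M^\kappa)_{vv}/\theta_v=\zeta_v^\top M\zeta_v .
\end{equation}
The method keeps $Y_v\le1.001$. A value of $g_e$ close to $1$ then says that the endpoints of $e$ are joined by many short walks.

\paragraph{Residuals.}
Each variable also stores an estimate $\hat g_c$ of $g_c$ and a lagged weight $\bar\theta_c\in[\theta_c/2,\theta_c]$. Each arc variable stores an offset $o_c\ge0$. With $\theta_v^0=\nu_v^{\kappa/(\kappa+1)}$, define
\begin{equation}\label{eq:z}
z_c=\begin{cases}
s_e/\sigma_k+\hat g_c-0.99+\La^{-1}\log\theta_c+o_c,& c=(e,k),\\
1+\hat g_c+\La^{-1}\log(\theta_c/\theta_v^0),& c=(v,k).
\end{cases}
\end{equation}
For arc variables, $z_c=0$ is the Gibbs relation at temperature $\sigma_k/\La$, with a cost corrected by the barrier. We also use the function
\[
\phi(a)=h\La^{-9}\bigl(\cosh(\La^9a)-1\bigr),\qquad \phi'(a)=h\sinh(\La^9a).
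\]

\paragraph{Algorithm 1 (annealed Sinkhorn--Newton).}
Start from $\beta=1$, $y=0$ and $o=0$, with $\theta_{(e,k)}=\tau$, $\theta_{(v,k)}=\theta^0_v$ and $\bar\theta=\theta$. Initialise $\hat g$ as the value of $\nabla F$ when all arc weights are set to zero. Repeat the following step until $\beta\ge1/\sigma_K$. A superscript $+$ denotes the new value.
\begin{enumerate}
\item Compute $\tilde g$ with $\|\tilde g-g\|_\infty\le\La^{-17}$. Put $u_c=\min\{\mu_cz_c,U\}$, and call $c$ \emph{saturated} if $u_c=U$.
\item For $\Delta\in\R^N$, let $D_{(e,k)}=(B\Delta)_e/\sigma_k$ and $D_{(v,k)}=0$. Minimise
\begin{equation}\label{eq:Phi}
\Phi(\Delta)=\sum_c\bar\theta_c\bigl(\tfrac12\mu_cD_c^2-u_cD_c\bigr)-h\,\ell^\top\Delta+\tau\sum_v\cosh(\Delta_v/r)
\end{equation}
to the accuracy of Lemma~\ref{lem:newton}. Set $y^+=y+\Delta$ and $\beta^+=(1+h)\beta$.
\item Put $\bar\rho_c=\mu_cD_c-u_c$ and
\[
\theta_c^+=(1+h)\theta_c+\bar\theta_c\bar\rho_c,\qquad
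\bar\theta_c^+=\begin{cases}\min\{\theta_c^+,\bar\theta_c\},&c\text{ saturated},\\
\min\{\theta_c^+,(1+\La^{-2}\mu_c)\bar\theta_c\},&\text{otherwise}.\end{cases}
\]
If an arc variable has $\theta_c^+\le\tau$, \emph{floor} it: set $\theta_c^+=\bar\theta_c^+=\tau$ and $o_c=0$.
\item Put $\rho_c=\theta_c^+/\theta_c-1$, $\gamma_c=\rho_c+\phi'(\tilde g_c-\hat g_c)$ and $\hat g_c^+=\hat g_c+\La^6\gamma_c$.
\item If an arc variable has $\theta_c^+>2\bar\theta_c^+$, \emph{reset} it: set $\bar\theta_c^+=\theta_c^+$ and raise $o_c$ until $z_c^+=0$.
\end{enumerate}
Return the cheapest of the plans $R(\pi_t)$ over all iterations $t$.

\begin{remark}[Relation to Sinkhorn]
As in \cite{LB}, the potentials are carried over when $\beta$ increases. The quadratic part of \eqref{eq:Phi} is a Newton model for restoring both marginals at once, and the last term confines the step to a box. A reset forgives a constraint whose weight is growing too quickly. The main difficulty is to show that little mass is affected by resets.
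\end{remark}

\subsection{Convergence results}

\begin{theorem}[Convergence rate]\label{thm:conv}
Algorithm 1 stops after $T=O(\La^{171}\e^{-1/2})$ steps. It returns a plan in $\Gamma(p,q)$ of cost at most $\OT(p,q)+\e$.
\end{theorem}

\begin{proof}[Proof sketch]
We ignore powers of $\La$. An energy estimate (Proposition~\ref{prop:energy}) shows that the squared relative changes of the weights, weighted by $\theta$ and summed over the whole run, amount to $O(h)$. The same estimate keeps $\ell$ bounded.

Scale $k$ responds to the potentials over windows of $2^k$ steps. Hence the variables that change appreciably within a window have total weight $O(2^kh)$, summed over all windows. The barrier converts this into a bound of the same order on the mass of the \emph{vertices} near which scale $k$ can fail, however dense the graph is (Proposition~\ref{prop:windows}).

A failure at scale $k$ violates a dual constraint by only $O(\sigma_k)$, because the coarser scales still hold. Each scale therefore contributes an error of order $2^kh\,\sigma_k\approx h^2$. Thus $h\approx\sqrt\e$ suffices. The full proof occupies Sections~\ref{sec:barrier}--\ref{sec:finish}.
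\end{proof}

\section{Parallel complexity}\label{sec:par}

The function \eqref{eq:Phi} is a Laplacian quadratic form plus separable terms. The maximum principle gives a short way to minimise it.

\begin{lemma}[Newton step]\label{lem:newton}
Let $\Phi(\Delta)=\frac12\Delta^\top L\Delta-a^\top\Delta+\tau\sum_v\cosh(\Delta_v/r)$, where $L$ is a graph Laplacian and the entries of $L$ and $a$ are at most $P^{10}$ in absolute value. Then $O(\La^2)$ SDD solves produce $\Delta$ with $\|\Delta\|_\infty\le\La r$ and $\|\nabla\Phi(\Delta)\|_1\le P^{-10}$.
\end{lemma}

\begin{theorem}[Work and depth]\label{thm:par}
With high probability, a plan in $\Gamma(p,q)$ of cost at most $\OT(p,q)+\e$ can be computed in
\[
\text{depth }\ \tO(\e^{-1/2})\qquad\text{and}\qquad\text{work }\ \tO\bigl((S+m+n)\,\e^{-1/2}\bigr).
\]
The plan is represented as a matrix supported on the listed entries plus a rank-one matrix.
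\end{theorem}

\begin{corollary}[Bipartite matching]\label{cor:match}
In a bipartite graph with $S$ edges and no isolated vertices, a matching of at least $1-\e$ times the maximum size can be found with high probability in depth $\tO(\e^{-1/2})$ and work $\tO(S\e^{-1/2})$.
\end{corollary}

These statements are proved in Section~\ref{sec:implement}.

\begin{remark}[Comparison with earlier bounds]
For every fixed $a\in(0,1)$ and $\e=N^{-a}$, the depth is $\tO(N^{a/2})$. This is polynomially smaller than both $N^a$ \cite{JST} and $N^{1/2}$ \cite{LS,BGJV}. On dense inputs the work exceeds that of \cite{BGJV,CKL}, so the gain over those algorithms is in depth only.
\end{remark}

\section{Conclusion}\label{sec:conc}

Annealing combined with Laplacian solves approximates optimal transport in $\tO(\e^{-1/2})$ near-linear parallel iterations. We have not tried to optimise the powers of $\La$, and as stated they rule out practical use. We prove no lower bound on depth. It would be interesting to know whether a single-temperature method, such as IPOT with box-constrained Newton steps, can attain the same rate.

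\section{Proofs}\label{sec:proofs}

Constants in $O(\cdot)$ are absolute and do not depend on $C_0$. Put $\Theta=\sum_c\theta_c$. Within a step we write $\langle a,a'\rangle=\sum_c\theta_ca_ca'_c$, using the weights at the start of the step, and $\|\cdot\|$ for the associated norm. We call $O(P^{-10})$ \emph{negligible}. We have $1/h\le P$, $1/\sigma_K\le P^2$ and $T=O(h^{-1}\log P)\le P^2$, and there are at most $P^3$ variables.

Let $z^{\rm ex}_c$ be \eqref{eq:z} with $g_c$ in place of $\hat g_c$. We prove by induction on time that all variables and arcs satisfy
\begin{equation}\label{eq:inv}
\text{(a) }\Theta\le\La^2,\quad
\text{(b) }s_e\ge-\sigma_0,\quad
\text{(c) }|\phi'(g_c-\hat g_c)|\le4\La^{-24},\quad
\text{(d) }z^{\rm ex}_{(v,k)}\ge-\tfrac12\La^{-2}.
\end{equation}
Initially $s_e\ge1$, the vertex residuals vanish, and $g-\hat g$ is negligible, so \eqref{eq:inv} holds. From now on we fix a horizon $t_*$, assume \eqref{eq:inv} at all times before $t_*$, and study the steps $t<t_*$. Section~\ref{sec:step} proves (c) and (d) at time $t_*$, and Section~\ref{sec:finish} proves (a) and (b).

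\subsection{Properties of the barrier}\label{sec:barrier}

Call $\theta$ \emph{admissible} if $\Theta\le2\La^2$ and $Y_v\le1.002$ at every scale.

\begin{lemma}\label{lem:barrier}
Let $\theta$ be admissible, fix a scale $k\ge1$, and let $\Theta_k$ be its total weight.
\begin{enumerate}
\item[(i)] We have $\theta_v\ge\nu_v/2$, $\|M\|_{\rm op}\le1.001$, and $|(M^j)_{uv}|\le1.003\sqrt{\theta_u\theta_v}$ for $j\in\{\kappa-2,\kappa-1\}$. In particular $\|\zeta_v\|_2^2\le1.003$ and $0\le g_e\le1.003$.
\item[(ii)] The operator $H=\nabla^2F_k\diag(\theta)$ has norm $O(\La^2)$ for both $\|\cdot\|_\infty$ and $\|\cdot\|$. Moreover $\langle\rho,H\rho\rangle\ge-O(\La^{-2})\|\rho\|^2$ for every $\rho$.
\item[(iii)] $\sum_e\theta_e(g_e-0.99)+\sum_v\theta_v(1+g_v)\ge0.004\,\Theta_k-6$.
\item[(iv)] Let $\mathcal D$ be a set of variables of scale $k$. Obtain $A^\circ$ from $A$ by omitting the terms of the arcs in $\mathcal D$ and setting the rows and columns of the vertices in $\mathcal D$ to zero. Define $M^\circ$ and $\zeta_v^\circ$ from $A^\circ$ and $\Omega$. Then
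\[
\sum_v\nu_v\|\zeta_v-\zeta_v^\circ\|_2^2=O(\La^2)\sum_{c\in\mathcal D}\theta_c .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound follows from $Y_v\ge\nu_v^\kappa/\theta_v^{\kappa+1}$. The second follows from $\|M\|_{\rm op}^\kappa\le\sum_v\theta_vY_v\le3\La^2$. Jensen's inequality and $\theta_v\ge1/(2N)$ give $(M^j)_{vv}\le(\theta_vY_v)^{j/\kappa}\le1.003\,\theta_v$. Positive definiteness gives the off-diagonal bound.

(ii) Each $g_c$ is a sum of Laurent monomials of one sign, whose exponents have absolute sum at most $2\kappa+1$. Hence row $c$ of $H$ has absolute sum at most $(2\kappa+1)|g_c|$. Since $H$ is self-adjoint for $\langle\cdot,\cdot\rangle$, both norm bounds follow.

Now replace $\theta_c$ by $\theta_c(1+\lambda\rho_c)$. Then $\Omega^{-1}A$ becomes similar to
\[
(I+\lambda E)^{-1}(M+\lambda G)=M+\lambda Z-\lambda^2EZ+O(\lambda^3),\qquad Z=G-EM,
\]
where $E=\diag(\rho_v)$ and $G$ is symmetric. Therefore
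\[
\langle\rho,H\rho\rangle=\sum_{j=0}^{\kappa-2}\tr(M^jZM^{\kappa-2-j}Z)-2\tr(M^{\kappa-1}EZ).
\]
Expand this in an orthonormal eigenbasis of $M$ and symmetrise over pairs $(i,j)$. Consider a pair with eigenvalues $a\ge a'$. Put $X=G_{ij}-aE_{ij}$ and $Q=\sum_{l=0}^{\kappa-2}a^la'^{\kappa-2-l}\ge(\kappa-1)a'^{\kappa-2}$. Its contribution is
\[
QX^2-2a'^{\kappa-1}E_{ij}X-a'^{\kappa-1}(a-a')E_{ij}^2
\ge-\Bigl(\frac{a'^{2\kappa-2}}{Q}+\frac{a^\kappa}{\kappa}\Bigr)E_{ij}^2
\ge-\frac{2a^\kappa}{\kappa-1}E_{ij}^2 .
\]
Summing gives $\langle\rho,H\rho\rangle\ge-\frac4{\kappa-1}\tr(M^\kappa E^2)=-\frac4{\kappa-1}\sum_v\theta_vY_v\rho_v^2$.

(iii) Writing $\tr M^\kappa$ in two ways gives $\sum_e\theta_eg_e+\sum_v\nu_v\|\zeta_v\|_2^2=\sum_v\theta_vY_v$. The left side of (iii) is thus at least $\sum_v\theta_v-0.99\sum_e\theta_e-6$. It remains to use $\sum_e\theta_e\le\one^\top A\one\le1.001\sum_v\theta_v$.

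(iv) Since $0\le M^\circ\le M$ entrywise, (i) gives
\[
\sum_v\theta_v\|\zeta_v-\zeta^\circ_v\|_2^2
\le\tr M^{2d}-\tr(M^\circ)^{2d}
\le2d\tr\bigl(M^{2d-1}(M-M^\circ)\bigr)
\le3d\,\one^\top(A-A^\circ)\one .
\]
Omitting an arc removes $\theta_e$ from $\one^\top A\one$. Deleting a vertex removes at most $2(A\one)_v\le4A_{vv}\le5\theta_v$.
\end{proof}

\subsection{One-step estimates}\label{sec:step}

By (c) we have
\begin{equation}\label{eq:track}
\|g-\hat g\|_\infty\le\La^{-8}.
\end{equation}
By (a) and (d) we have $Y_v\le1.001$, so $\theta$ is admissible. The logarithmic terms in \eqref{eq:z} are at most $0.001$ in absolute value.

For an arc variable, (b) gives $|u_c|\le U$. Hence Lemma~\ref{lem:newton} applies to \eqref{eq:Phi} and gives $\mu_c|D_c|\le U/4$, so $|\rho_c|\le3U$. Writing $\check z_c=z_c-D_c$, we have
\begin{equation}\label{eq:rate}
-\mu_c\check z_c\le\bar\rho_c\le-\mu_c\min\{\check z_c,1\},
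\end{equation}
with equality on the left if $c$ is not saturated. If $c$ is saturated and is not floored, then $\rho_c\le-U/5$.

For a vertex variable, (d) and \eqref{eq:track} give $-U\le\rho_c\le\La^{-24}$, and the identity $\bar\theta_c=\theta_c$ is preserved.

Thus $\|\rho\|_\infty\le\La^{-24}$, and the segment from $\theta$ to $\theta^+$ is admissible. Integrating Lemma~\ref{lem:barrier}(ii) along it gives $g^+-g=\bar H\rho$, where $\bar H$ satisfies the same bounds as $H$.

\paragraph{Proof of (c).}
Put $f=g-\hat g$. By (c) we have $\|\gamma\|_\infty=O(\La^{-24})$, so $f^+-f=\bar H\rho-\La^6\gamma$ has entries $O(\La^{-18})$. Recall that $\gamma_c-\rho_c=\phi'(\tilde g_c-\hat g_c)$ and that $|\phi''|\le\La^9(|\phi'|+h)$. It follows that
\begin{equation}\label{eq:phi}
\phi'(a)=\gamma_c-\rho_c+O(\La^{-8})\bigl(|\gamma_c-\rho_c|+h\bigr)
\quad\text{for all $a$ between $f_c$ and $f_c^+$.}
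\end{equation}
If $|\phi'(f_c)|\le3\La^{-24}$, this proves (c) after the step. Otherwise $\gamma_c$ has the sign of $f_c$ and $|\gamma_c|\ge\La^{-24}$, so $\La^6|\gamma_c|>|(\bar H\rho)_c|$. Then $f_c$ moves towards zero. It does not cross zero, because $|f_c|\ge\La^{-9}$.

\paragraph{Proof of (d).}
In one step $z_v^{\rm ex}$ changes by $O(\La^{-22})$, so we may assume $z_v^{\rm ex}\le-\La^{-2}/4$. Then $\rho_v\ge\La^{-24}/5$. Every monomial of $Y_v$ contains a factor $1/\theta_v$, and therefore
\[
Y_v^+\le Y_v(1+3U)^\kappa(1-U)^{-\kappa}(1+\rho_v)^{-1}\le Y_v .
\]
Hence $z_v^{\rm ex}$ increases.

\paragraph{Resets.}
Let $\delta=\La^6\gamma+\La^{-1}\log(1+\rho)$, which has entries $O(\La^{-18})$. For a variable that is not floored, the new residual before any reset is $\check z_c+\delta_c$.

A reset can occur only if $c$ is unsaturated and $\rho_c>\La^{-2}\mu_c$. Since $h/\mu_c\le\La^{-142}$, this forces $\check z_c\le-\La^{-2}/2$, and so
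\begin{equation}\label{eq:reset}
\check z_c+\delta_c\le-\La^{-2}/4 .
\end{equation}
In particular, a reset does raise the offset. By (b), all offsets and residuals are $O(P^2)$.

\subsection{The energy estimate}

Let $\psi_c(0)=0$ and $\psi_c'(z)=\min\{\mu_cz,U\}$. Define the energy and the dissipation by
\[
\mathcal L=\sum_c\bar\theta_c\psi_c(z_c)+\sum_c\theta_c\phi(f_c),\qquad
\mathcal E=\La^{-1}\|\rho\|^2+\La^6\|\gamma\|^2 .
\]
Let $\mathcal R$ be the decrease of $\mathcal L$ caused by the resets of a step. By \eqref{eq:reset}, a reset of $c$ contributes at least $\La^{-4}\mu_c\theta_c/64$ to $\mathcal R$.

\begin{proposition}\label{prop:energy}
For $t\le t_*$ we have $\|\ell_t\|_1\le4$ and $\mathcal L_t+\sum_{t'<t}(\mathcal E_{t'}+\mathcal R_{t'})\le r$.
\end{proposition}

\begin{proof}
We omit negligible terms. These include all effects of flooring, since a floored variable has weight at most $2\tau$. The other variables satisfy $\bar\theta_c\bar\rho_c=\theta_c(\rho_c-h)$.

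\emph{The first sum in $\mathcal L$.} Since $\psi_c''\le\mu_c$ and $u_c=\mu_cD_c-\bar\rho_c$,
\[
\psi_c(z_c-D_c+\delta_c)-\psi_c(z_c)
\le u_c(\delta_c-D_c)+\tfrac12\mu_c(\delta_c-D_c)^2
\le\bar\rho_cD_c-\bar\rho_c\delta_c+\tfrac12\mu_c\delta_c^2 .
\]
Before resets, $\bar\theta_c$ can increase only when $c$ is unsaturated. In that case $\mu_c(\check z_c+\delta_c)=\mu_c\delta_c-\bar\rho_c$, so the increase costs at most $\La^{-2}\bar\theta_c(\bar\rho_c^2+\mu_c^2\delta_c^2)$. Altogether, the first sum changes by at most
\begin{equation}\label{eq:first}
\sum_c\bar\theta_c\bar\rho_cD_c-\langle\rho-h\one,\delta\rangle+\La^{-22}\|\delta\|^2+2\La^{-2}\|\rho-h\one\|^2-\mathcal R .
\end{equation}

\emph{The second sum.} By \eqref{eq:phi} and $\phi\le\La^{-9}|\phi'|$, it changes by at most
\begin{equation}\label{eq:second}
\langle\gamma-\rho,f^+-f\rangle
+O(\La^{-8})\bigl(\|\gamma\|+\|\rho\|+h\sqrt\Theta\bigr)\bigl(\La^2\|\rho\|+\La^6\|\gamma\|\bigr).
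\end{equation}

\emph{Dissipation.} Since $\delta+(f^+-f)=\bar H\rho+\La^{-1}\log(1+\rho)$, Lemma~\ref{lem:barrier}(ii) gives
\begin{align*}
-\langle\rho,\delta\rangle+\langle\gamma-\rho,f^+-f\rangle
&=-\langle\rho,\bar H\rho+\La^{-1}\log(1+\rho)\rangle+\langle\gamma,\bar H\rho\rangle-\La^6\|\gamma\|^2\\
&\le-\tfrac12\La^{-1}\|\rho\|^2+O(\La^2)\|\gamma\|\|\rho\|-\La^6\|\gamma\|^2\le-\mathcal E/4 .
\end{align*}
We also have $\|\delta\|^2=O(\La^6\mathcal E)$, so $h\langle\one,\delta\rangle\le\mathcal E/16+O(\La^6h^2\Theta)$. Apart from the first and last terms of \eqref{eq:first}, the remaining terms of \eqref{eq:first} and \eqref{eq:second} total at most $\mathcal E/16+O(h^2\Theta)$.

\emph{The potentials.} Let $W_v=(\tau/r)\sinh(\Delta_v/r)$. The equation $\nabla\Phi(\Delta)=0$ says that the flow $\sum_k\bar\theta_{(e,k)}\bar\rho_{(e,k)}/\sigma_k$ has image $h\ell-W$ under $B^\top$. Hence $\ell^+-\ell=W$. Since $W_v\Delta_v\ge r|W_v|-2\tau$,
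\[
\sum_c\bar\theta_c\bar\rho_cD_c=\Delta^\top(h\ell-W)\le h\,\ell^\top\Delta-r\|\ell^+-\ell\|_1 .
\]

Combining these bounds,
\begin{equation}\label{eq:onestep}
\mathcal L^+-\mathcal L+\mathcal E/8+\mathcal R+r\|\ell^+-\ell\|_1\le h\,\ell^\top\Delta+O(\La^8h^2).
\end{equation}
By (b) for the ground arcs, every $y_t$ with $t\le t_*$ has oscillation at most $3$. The entries of $\ell$ sum to zero and $\|\ell_0\|_1\le3$. Summation by parts therefore gives
\[
\sum_{t'<t}\ell_{t'}^\top(y_{t'+1}-y_{t'})=O\Bigl(1+\sum_{t'<t}\|\ell_{t'+1}-\ell_{t'}\|_1\Bigr).
\]
Now sum \eqref{eq:onestep}. Since $r=\La^{10}h$, the increments of $\ell$ are absorbed on the left. The initial energy is negligible, and what remains on the right is $O(\La^9h)$. Both claims follow.
\end{proof}

\subsection{Dual feasibility on time windows}

Extend the run to negative times by its initial state. At negative steps we set $\rho=\gamma=0$ and regard every arc variable as floored. To step $t$ we attach the slacks at $y_{t+1}$ and the values of $\theta$, $g$, $\hat g$ at time $t$.

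For $0\le k\le K+8$, partition the steps $t<t_*$ into \emph{level-$k$ windows} of length $w_k=2^k\La^{31}$, counting backwards from $t_*$. These partitions are nested, and $\mu_kw_k=\La^3$. We write $\avg_J$ for the average over a set $J$ of steps.

\begin{proposition}\label{prop:windows}
There are vertex sets $\mathcal B_1,\dots,\mathcal B_K$ with $\nu(\mathcal B_k)=O(2^k\La^{161}h)$ and the following property. If $0\le k\le K$ and an arc $e$ has no endpoint in $\mathcal B_1\cup\dots\cup\mathcal B_k$, then $\avg_Js_e\ge-\sigma_k/10$ for every level-$k$ window $J$.
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection{The exceptional vertices}

Fix $k\ge1$. A \emph{$k$-block} is a union $I$ of two consecutive level-$(k+8)$ windows that contains a nonnegative step. Call a variable $c$ of scale $k$ \emph{disturbed in $I$} if it is floored or reset during $I$, or if
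\[
\sum_{t\in I}\bigl(|\rho_c|+\La^6|\gamma_c|\bigr)\ge\La^{-28}.
\]
Let $\mathcal D$ be the set of these variables. We first bound their weight.

If the displayed inequality holds, Cauchy--Schwarz gives
\[
\min_I\theta_c\le2\La^{56}|I|\sum_{t\in I}\theta_c(\rho_c^2+\La^{12}\gamma_c^2).
\]
If $c$ is floored, then $\min_I\theta_c\le2\tau$. If $c$ is reset, then $\min_I\theta_c$ is at most $64\La^4/\mu_c$ times its contribution to $\mathcal R$. In all cases, $|(\theta_c^+)^{1/2}-\theta_c^{1/2}|\le\theta_c^{1/2}|\rho_c|$ gives
\[
\max_I\theta_c\le2\min_I\theta_c+2|I|\sum_{t\in I}\theta_c\rho_c^2 .
\]
Therefore, up to a negligible term,
\begin{equation}\label{eq:disturbed}
\sum_{c\in\mathcal D}\max_I\theta_c=O(2^k\La^{93})\sum_{t\in I}(\mathcal E_t+\mathcal R_t).
\end{equation}

Define $\zeta_v^\circ$ at each step of $I$ using this fixed set $\mathcal D$. Put $v$ in $\mathcal B_k$ if $\avg_I\|\zeta_v-\zeta_v^\circ\|_2^2>\La^{-56}$ for some $k$-block $I$. Each step lies in at most two $k$-blocks. Lemma~\ref{lem:barrier}(iv), \eqref{eq:disturbed} and Proposition~\ref{prop:energy} give
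\[
\nu(\mathcal B_k)=O(2^k\La^{151}r)=O(2^k\La^{161}h).
\]

\begin{lemma}\label{lem:steady}
Let $I$ be a $k$-block and let $e=(u,v)$ have no endpoint in $\mathcal B_k$. There is a constant $g^\circ$ with $\avg_I|g_{(e,k)}-g^\circ|=O(\La^{-26})$. If $g^\circ\ge0.9$, there is also a constant $s^\circ$ with $\avg_I|s_e-s^\circ|=O(\La^{-26})\sigma_k$.
\end{lemma}

\begin{proof}
The entries of $\zeta_v^\circ$ are sums of positive monomials in the undisturbed weights, whose exponents have absolute sum at most $\kappa$. Each such weight varies by a factor $1+O(\La^{-28})$ on $I$. Hence $\zeta^\circ_u$ and $\zeta_v^\circ$ vary by $O(\La^{-26})$. The first claim holds with $g^\circ=\frac14\|\zeta_u^\circ+\zeta_v^\circ\|_2^2$, evaluated at the start of $I$.

If $g^\circ\ge0.9$, then $(\zeta_u^\circ)^\top\zeta_v^\circ>0$, since both vectors have squared norm at most $1.003$. Thus $u$ and $v$ are joined, ignoring orientation, by at most $2d$ arcs whose scale-$k$ variables are undisturbed.

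Let $c=(e',k)$ be one of these variables. It is never saturated on $I$, since $U/5>\La^{-28}$. Hence $\mu_k|\check z_c|=|\bar\rho_c|\le2(|\rho_c|+h)$, which gives $\avg_I|\check z_c|=O(\La^{-28})$. On $I$ the offset $o_c$ is constant, while $\hat g_c$ and $\log\theta_c$ vary by $O(\La^{-28})$. By \eqref{eq:z}, the average distance of $s_{e'}/\sigma_k$ from a constant is $O(\La^{-28})$.

Up to a constant, $s_e$ is a signed sum of at most $2d=2\La^2$ such slacks. This proves the second claim.
\end{proof}

\subsubsection{Induction over the scales}

Fix an arc $e$. Call a level-$k$ window $J$ \emph{near} if $\avg_Js_e\le2\sigma_k$. We prove by induction on $k$ that, if $e$ has no endpoint in $\mathcal B_1\cup\dots\cup\mathcal B_k$, then
\begin{equation}\label{eq:near}
\avg_J\bigl(s_e/\sigma_k+g_{(e,k)}\bigr)\ge0.98\qquad\text{for every near level-$k$ window }J .
\end{equation}
Since $g_{(e,k)}\le1.003$, this implies Proposition~\ref{prop:windows}.

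\paragraph{The input is steady around a near window.}
Let $J$ be near, and let $I$ be the union of $J$ and its predecessor. Since the initial slack is at least $1$, $J$ contains a nonnegative step. We claim that, for suitable constants $s^\circ$ and $g^\circ$,
\begin{equation}\label{eq:steady}
\avg_I|s_e-s^\circ|=O(\La^{-9})\sigma_k,\qquad \avg_I|g_{(e,k)}-g^\circ|=O(\La^{-26}).
\end{equation}
The second bound is trivial for $k=0$. For $k\ge1$ it follows from Lemma~\ref{lem:steady}, applied to a $k$-block containing $I$.

For $k\le8$, the first bound follows from $\|\Delta\|_\infty\le\La r=\La^{-40}\sigma_0$. For $k>8$, put $j=k-8$, so that $I$ is a $j$-block. Some level-$j$ window inside $J$ has average slack at most $2\sigma_k=\sigma_j/128$. By \eqref{eq:near} at scale $j$, the average of $g_{(e,j)}$ on that window is at least $0.97$. Thus the constant given by Lemma~\ref{lem:steady} at scale $j$ is at least $0.9$, and that lemma gives the first bound.

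\paragraph{The weight passes through the floor.}
Let $J_1,J_2,\dots$ be a maximal run of near windows, and let $J_0$ be the window preceding it. Write $\theta$, $\mu$, $o$, $\check z$ for the quantities belonging to $(e,k)$. On $J_i$, decompose
\[
s_e/\sigma_k+\hat g_{(e,k)}-0.99=a_i+\eta_t ,
\]
where $a_i$ is the average of the left side over $J_i$. By \eqref{eq:steady} and \eqref{eq:track},
\[
\avg_{J_i}|\eta_t|\le\La^{-7}\quad(i\ge0),\qquad |a_i-a_{i-1}|\le\La^{-7}\quad(i\ge1).
\]
Since $J_0$ is not near, $a_0\ge1$. On $J_i$ we have
\[
\check z=\varphi+\eta_t+o,\qquad\text{where }\varphi=a_i+\La^{-1}\log\theta .
\]

On $J_0$, therefore, $\check z\ge0.99+\eta_t$. Suppose that the variable is never floored in $J_0$. By \eqref{eq:rate}, $\log\theta$ changes by at most $h-\mu/4$ at each step with $\eta_t\ge-0.49$. At each other step it changes by at most $h+\mu|\eta_t|$, and such steps form a fraction at most $3\La^{-7}$ of $J_0$. So $\log\theta$ falls by at least $\La^3/5$, contradicting $\tau\le\theta\le2\La^2$.

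The variable is thus floored at some step of $J_0$. Just after that step we have $o=0$, $\bar\theta=\theta$ and $\varphi>0$.

\paragraph{No reset occurs afterwards.}
Write $a_+$ and $a_-$ for positive and negative parts. As long as $o=0$, the left inequality in \eqref{eq:rate} gives
\[
\log\theta^+-\log\theta\ge-2\mu\check z_++\tfrac14\mu\check z_- .
\]
Within a window this implies
\[
(\varphi^+)_-\le\Bigl(1-\frac{\mu}{4\La}\Bigr)\varphi_-+\frac{2\mu}{\La}|\eta_t| .
\]
Over a full window, the contraction factors multiply to at most $\exp(-\La^2/4)$, and the last terms sum to at most $2\La^{-5}$. Between windows, $\varphi$ jumps by at most $\La^{-7}$. Hence $\varphi_-\le5\La^{-5}$ for as long as $o=0$.

Next, \eqref{eq:rate} gives $\rho_+\le h+\mu\check z_-$. The sum of $\rho_+$ over the steps of any one window that lie in this period is therefore at most
\[
hw_k+\La^3(5\La^{-5}+\La^{-7})\le\tfrac14 .
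\]
Let $\lambda=\log(\theta/\bar\theta)$. Whether or not the variable is saturated, Step 3 of the algorithm gives
\[
\lambda^+\le\bigl(\lambda+\rho_+-\tfrac12\La^{-2}\mu\bigr)_+ .
\]
The subtracted terms sum to $\La/2$ over a full window. Every interval consists of full windows and at most two partial ones, so $\lambda\le1/2<\log2$. No reset occurs, and $o$ remains zero until the end of the run of near windows.

It follows that $\varphi\ge-5\La^{-5}$ on each $J_i$ with $i\ge1$, and hence $a_i\ge-0.002$. Together with \eqref{eq:track}, this proves \eqref{eq:near} and Proposition~\ref{prop:windows}. \qed

\subsection{Proof of Theorem~\ref{thm:conv}}\label{sec:finish}

\paragraph{Proof of (b).}
For $k=0$, Proposition~\ref{prop:windows} applies to every arc. Slacks vary by $O(\La^{-9})\sigma_0$ within a level-$0$ window. Hence (b) holds at time $t_*$.

\paragraph{A time with an almost feasible dual.}
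Let $V^*=1+\OT(p,q)$. Turn an optimal plan into a flow $x^*$ by routing its unlisted entries through the ground vertex. Then $B^\top x^*=b$, $\bar C^\top x^*=V^*$ and $\|x^*\|_1\le2$. The arcs incident to a vertex $v$ carry total flow at most $\nu_v$.

Let $J$ be the last level-$K$ window. If $k$ is the smallest index for which an arc $e$ meets $\mathcal B_k$, then $\avg_Js_e\ge-\sigma_k$, because $J$ is a union of level-$(k-1)$ windows. If there is no such index, then $\avg_Js_e\ge-\sigma_K$. Thus
\[
\avg_J(V^*-b^\top y)=\avg_Js^\top x^*
\ge-2\sigma_K-\sum_{k=1}^K\sigma_k\nu(\mathcal B_k)
\ge-2\sigma_K-O(\La^{213}h^2)\ge-3\sigma_K .
\]
There is therefore a time $t$ with $\max\{0,t_*-w_K\}\le t\le t_*$ at which $b^\top y\le V^*+3\sigma_K$. We now work at this time.

\paragraph{The primal cost.}
Lemma~\ref{lem:barrier}(iii), whose conclusion is trivial at scale $0$, and \eqref{eq:track} give
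\[
\sum_c\theta_cz_c\ge s^\top x+0.002\,\Theta-6K .
\]
For $z\ge0.001$ we have $z=O(\psi_c(z)/\mu_c)$. Proposition~\ref{prop:energy} then gives
\[
\sum_c\theta_cz_c\le0.001\,\Theta+O(r/\mu_K)\le0.001\,\Theta+1 .
\]
Finally, $s^\top x=\bar C^\top x-\beta b^\top y+\ell^\top y$, where $\ell^\top y=O(1)$ and $\beta\le2/\sigma_K$. Therefore
\begin{equation}\label{eq:gap}
\bar C^\top x-\beta V^*+0.001\,\Theta=O(K).
\end{equation}

Let $X$ be the total flow entering the ground vertex. The rank-one term in $R(\pi)$ has mass at most
\[
\|(p-\pi\one)_+\|_1+\|(\pi^\top\one-q)_+\|_1\le(X+\|\ell\|_1)/\beta .
\]
The ground arcs contribute at least $2X-\|\ell\|_1$ to $\bar C^\top x$. Since $1+C_{ij}\le2$,
\[
\beta\bigl(1+\langle C,R(\pi)\rangle\bigr)\le\bar C^\top x+3\|\ell\|_1 .
\]
Substituting into \eqref{eq:gap} gives
\begin{equation}\label{eq:final}
\beta_t\bigl(\langle C,R(\pi_t)\rangle-\OT(p,q)\bigr)+0.001\,\Theta_t=O(K).
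\end{equation}

\paragraph{Proof of (a) and conclusion.}
Both terms in \eqref{eq:final} are nonnegative, so $\Theta_t\le\La$. By Cauchy--Schwarz and Proposition~\ref{prop:energy},
\[
\sqrt{\Theta_{t_*}}\le\sqrt{\Theta_t}+\sum_{t\le t'<t_*}\|\rho_{t'}\|\le\sqrt\La+\sqrt{w_K\La r}\le\La .
\]
This proves (a) and completes the induction.

Now take $t_*=T$. Since $hw_K=\La^{-139}$, we have $\beta_t\ge\beta_T/2\ge1/(2\sigma_K)$. By \eqref{eq:final}, the cost gap of $R(\pi_t)$ is $O(K\sigma_K)\le\e$. \qed

\subsection{Proofs of the complexity bounds}\label{sec:implement}

\begin{proof}[Proof of Lemma~\ref{lem:newton}]
Every $\Delta$ with $\Phi(\Delta)\le\Phi(0)+1$ satisfies $\|\Delta\|_\infty=O(r\log P)\le\La r$, because of the $\cosh$ terms. Start from $\Delta=0$. Given $\Delta$, let $G=\nabla\Phi(\Delta)$ and
\[
E_1=\diag\bigl(\tau r^{-2}\cosh(\Delta_v/r)\bigr),\qquad E_2=\diag\bigl(10|G_v|/r\bigr).
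\]
Solve $(L+E_1+E_2)\xi=-G$ and move to $\Delta+\xi$.

At a coordinate $v$ maximising $|\xi_v|$ we have $\xi_v(L\xi)_v\ge0$. Hence $(E_1+E_2)_{vv}|\xi_v|\le|G_v|$, which gives $\|\xi\|_\infty\le r/10$. Put $Q=\xi^\top(L+E_1+E_2)\xi$. Taylor's theorem gives
\[
\Phi(\Delta+\xi)\le\Phi(\Delta)-0.4\,Q,\qquad
\|\nabla\Phi(\Delta+\xi)\|_1\le\|E_2\xi\|_1+\frac{\xi^\top E_1\xi}{r}\le\frac12\|G\|_1+\frac{5Q}{r}.
\]
The last step applies $a\le(1+a^2)/2$ with $a=10|\xi_v|/r$.

Consequently $\Psi=\Phi-\min\Phi+\frac r{20}\|\nabla\Phi\|_1$ decreases by at least $r\|G\|_1/40$. Convexity gives $\Phi(\Delta)-\min\Phi\le2\La r\|G\|_1$, so $\Psi$ contracts by a factor $1-\Omega(1/\La)$. Thus $O(\La^2)$ steps suffice.

All the systems are SDD, with eigenvalues between $P^{-O(1)}$ and $P^{O(1)}$. Solving them to relative error $P^{-C}$, for a large constant $C$, perturbs $\Phi$ and $\Psi$ by an arbitrarily small inverse power of $P$ per step. This does not affect the conclusion.
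\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
By \eqref{eq:g}, each $g_c$ is determined by inner products of the bounded vectors $\zeta_v$ and $M\zeta_v$. At each step and scale, draw a fresh normalised random sign matrix with $O(\La^{35})$ rows and multiply it by $M$ a total of $d+1$ times. This yields sketches of all these vectors, and hence $\tilde g$.

The matrix $M$ and the Laplacian in \eqref{eq:Phi} have $O(S+N)$ nonzero entries. So Steps 1 and 2 take $\tO(S+N)$ work and $\tO(1)$ depth. The other steps act entrywise. The plan $R(\pi_t)$ and its cost are computed within the same bounds, since all unlisted costs equal $1$. Theorem~\ref{thm:conv} and a union bound complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:match}]
Let $s^*$ be the maximum matching size. We first reduce the number of vertices, in the spirit of \cite{AJJST}. Maximal matchings can be computed in polylogarithmic depth and near-linear work \cite{II}. One of them gives a vertex cover $Z$ with $s^*\le|Z|\le2s^*$.

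Put $Z_0=Z$ and $l=\lfloor\log_2|Z|\rfloor+1$. In round $j=1,\dots,l$, find a maximal matching between two copies of $Z$ and the vertices outside $Z_{j-1}$. Add its outside endpoints to $Z_{j-1}$ to obtain $Z_j$.

We claim that $Z_l$ contains a maximum matching. Choose a maximum matching with the fewest endpoints outside $Z_l$, and suppose that some $v\in Z$ is matched outside $Z_l$. Start with $A_l=\{v\}$. Inductively, every vertex of $A_j\subset Z$ has a neighbour outside $Z_j$, so it received two private neighbours in round $j$. All these neighbours are matched, since otherwise an alternating path from $v$ would remove an outside endpoint. Their partners form a set $A_{j-1}\subset Z$ of size $2|A_j|$, each with a neighbour outside $Z_{j-1}$. Thus $|A_0|=2^l>|Z|$, a contradiction.

Pad both sides of the graph induced by $Z_l$ to size $n'=|Z_l|=\tO(s^*)$. Take uniform marginals, with cost $0$ on edges and $1$ elsewhere. The OT value is $1-s^*/n'$. Theorem~\ref{thm:par}, with accuracy $\e|Z|/(4n')$, gives a fractional matching of size at least $(1-\e/2)s^*$.

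Truncate its entries to $O(\log P)$ binary digits, losing at most $\e/2$. Then remove the digits one at a time by the standard Euler-tour rounding \cite{Coh}. The edges whose last digit is $1$ are split into two classes, alternating along maximal trails, and the larger class is rounded up and the other down. This preserves feasibility, does not decrease the size, and takes polylogarithmic depth and near-linear work.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ach} D. Achlioptas. Database-friendly random projections: Johnson--Lindenstrauss with binary coins. \emph{J. Comput. Syst. Sci.}, 2003.
\bibitem{ALOW} Z. Allen-Zhu, Y. Li, R. Oliveira, A. Wigderson. Much faster algorithms for matrix scaling. \emph{FOCS}, 2017.
\bibitem{AWR} J. Altschuler, J. Niles-Weed, P. Rigollet. Near-linear time approximation algorithms for optimal transport via Sinkhorn iteration. \emph{NeurIPS}, 2017.
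\bibitem{AJJST} S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. \emph{SODA}, 2022.
\bibitem{BJKS} J. Blanchet, A. Jambulapati, C. Kent, A. Sidford. Towards optimal running times for optimal transport. arXiv:1810.07717.
\bibitem{BGJV} J. van den Brand, H. Gholizadeh, Y. Jiang, T. de Vos. Parallel minimum cost flow in near-linear work and square root depth for dense instances. \emph{SPAA}, 2025.
\bibitem{CKL} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.
\bibitem{CS} S. J. K. Chin, M. Schiffer. Annealed Sinkhorn with momentum: certified unregularized optimal transport in linear memory. arXiv:2609.33814.
\bibitem{Chi} L. Chizat. Annealed Sinkhorn for optimal transport: convergence, regularization path and debiasing. arXiv:2408.11620.
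\bibitem{Coh} E. Cohen. Approximate max-flow on small depth networks. \emph{SIAM J. Comput.}, 1995.
\bibitem{CMTV} M. B. Cohen, A. Madry, D. Tsipras, A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. \emph{FOCS}, 2017.
\bibitem{Cut} M. Cuturi. Sinkhorn distances: lightspeed computation of optimal transport. \emph{NeurIPS}, 2013.
\bibitem{DGK} P. Dvurechensky, A. Gasnikov, A. Kroshnin. Computational optimal transport: complexity by accelerated gradient descent is better than by Sinkhorn's algorithm. \emph{ICML}, 2018.
\bibitem{II} A. Israeli, A. Itai. A fast and simple randomized parallel algorithm for maximal matching. \emph{Inform. Process. Lett.}, 1986.
\bibitem{JST} A. Jambulapati, A. Sidford, K. Tian. A direct $\tilde O(1/\epsilon)$ iteration parallel algorithm for optimal transport. \emph{NeurIPS}, 2019.
\bibitem{KLS} T. Kathuria, Y. P. Liu, A. Sidford. Unit capacity maxflow in almost $O(m^{4/3})$ time. \emph{FOCS}, 2020.
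\bibitem{KLT} T. C. Kwok, L. C. Lau, K. C. Tung. Cheeger inequalities for vertex expansion and reweighted eigenvalues. \emph{FOCS}, 2022.
\bibitem{LS} Y. T. Lee, A. Sidford. Path finding methods for linear programming. \emph{FOCS}, 2014.
\bibitem{LB} D. Lipinski, M. Buze. Convergence of potential-preserving annealed Sinkhorn algorithm. arXiv:2611.30984.
\bibitem{MVV} K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 1987.
\bibitem{PS} R. Peng, D. A. Spielman. An efficient parallel solver for SDD linear systems. \emph{STOC}, 2014.
\bibitem{Qua} K. Quanrud. Approximating optimal transport with linear programs. \emph{SOSA}, 2019.
\bibitem{Sch} B. Schmitzer. Stabilized sparse scaling algorithms for entropy regularized transport problems. \emph{SIAM J. Sci. Comput.}, 2019.
\bibitem{Xie} Y. Xie, X. Wang, R. Wang, H. Zha. A fast proximal point method for computing exact Wasserstein distance. \emph{UAI}, PMLR 115, 2020.
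\end{thebibliography}

\end{document}
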